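\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
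\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\bsm}{\left(\begin{smallmatrix}}
\newcommand{\esm}{\end{smallmatrix}\right)}

\begin{document}
\title{The minimal genus of surfaces with infinite cyclic knot group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions for a knot to bound a locally flat surface of genus $g$ with infinite cyclic knot group in a given simply-connected $4$-manifold with boundary $S^3$. We deduce that the topological slice genus of every torus knot equals its Levine--Tristram signature bound, and that the $\Z$-genus and the algebraic unknotting number of every knot are computable. The main step is a local-to-global principle for Hermitian forms over $\Z[t^{\pm1}]$.
\end{abstract}
\maketitle

\section{Introduction}

Let $N$ be a compact, oriented, simply-connected topological $4$-manifold with boundary $S^3$. A \emph{$\Z$-surface} in $N$ is a compact, connected, oriented, locally flat, properly embedded surface whose complement has infinite cyclic fundamental group. We determine, for every $N$ and every knot $K\subseteq\partial N$, the genera of the $\Z$-surfaces with boundary $K$.

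Conway and Powell \cite{CP} showed that $\Z$-surfaces are governed by the equivariant intersection forms of their exteriors, and Conway, Piccirillo and Powell \cite{CPP} described the forms that occur. This work reduces the existence of a surface to an algebraic question: can the Blanchfield form of $K$ be presented by a Hermitian matrix of a prescribed size? We answer that question.

\subsection{Surfaces in $D^4$}

Write $\gtop(K)$ for the minimal genus of an oriented locally flat surface in $D^4$ bounded by $K$, and $g_\Z(K)\geq\gtop(K)$ for the minimal genus of a $\Z$-surface in $D^4$. For $\omega\in S^1$, let $\sigma_\omega(K)$ and $\eta_\omega(K)$ be the Levine--Tristram signature and nullity, with $\sigma_1=\eta_1=0$. Let $\Delta_K$ be the Alexander polynomial, and set
\[\wh\sigma(K):=\max\{|\sigma_\omega(K)| : \Delta_K(\omega)\neq0\},\qquad
\beta(K):=\max_{\omega\in S^1}\big(|\sigma_\omega(K)|+\eta_\omega(K)\big).\]
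Both numbers are even. The \emph{signature bound} is the inequality $\wh\sigma(K)\le 2\gtop(K)$; see \cite{Pow} for the topological category. We begin with the consequence of our work that is easiest to state.

\begin{theorem}\label{thm:torus}
For every torus knot, $\gtop(T_{p,q})=g_\Z(T_{p,q})=\frac12\wh\sigma(T_{p,q})$. In particular $\gtop(T_{p,q})/pq\to\frac14$ as $\min(p,q)\to\infty$.
\end{theorem}

The smooth slice genus of $T_{p,q}$ is $\frac12(p-1)(q-1)$, by Kronheimer and Mrowka \cite{KM}. Rudolph \cite{Rud} discovered that $\gtop$ can be smaller. Upper bounds for the asymptotic ratio of the two genera were obtained by Baader, Feller, Lewark and Liechti \cite{BFLL}, by McCoy \cite{McC}, who reached $2/3$, and by Baader, Banfield and Lewark \cite{BBL}, who reached $14/27$ and proved the signature bound sharp for $p=3$. Theorem~\ref{thm:torus} proves it sharp for all $p$ and $q$, so the ratio tends to $1/2$.

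For a general knot we need one more invariant. Set $\La:=\Z[t^{\pm1}]$, let $H_K$ be the Alexander module, and put
\[m(K):=\max_{\mathfrak n}\dim_{\La/\mathfrak n}H_K/\mathfrak nH_K,\]
where $\mathfrak n$ runs over the maximal ideals of $\La$. This is at most the number of generators of $H_K$, and so it is less than the bridge number of $K$.

\begin{theorem}\label{thm:genus}
Let $K$ be a knot, and write $\beta=\beta(K)$ and $m=m(K)$.
\begin{enumerate}
\item If $\beta>m$, then $2g_\Z(K)=\beta$.
\item If $\beta\le m$ and $m$ is odd, then $2g_\Z(K)=m+1$.
\item If $\beta\le m$ and $m$ is even, then $2g_\Z(K)=m$ if the congruence in Theorem~\ref{thm:main}~\eqref{it:det} holds for $N=D^4$ and $n=m$, and $2g_\Z(K)=m+2$ otherwise.
\end{enumerate}
There is an algorithm that computes $g_\Z(K)$ from a Seifert matrix.
\end{theorem}

The lower bounds $\beta$ and $m$ for $2g_\Z$ are well known. The upper bounds are new; compare Freedman's theorem that $g_\Z(K)=0$ when $\Delta_K=1$ \cite{FQ}, and Feller's bound $2\gtop(K)\le\deg\Delta_K$ \cite{Fel}. They show that the signature bound is nearly sharp whenever the Alexander module has few generators.

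\begin{corollary}\label{cor:slice}
Every knot satisfies $\wh\sigma(K)\le2\gtop(K)\le\wh\sigma(K)+2m(K)$. If $\wh\sigma(K)>m(K)$ and the roots of $\Delta_K$ on $S^1$ are simple, then $2\gtop(K)=\wh\sigma(K)$.
\end{corollary}

For instance, the topological slice genus of a two-bridge knot exceeds $\wh\sigma/2$ by at most one.

\subsection{Surfaces in simply-connected $4$-manifolds with boundary $S^3$}

Normalise $\Delta_K$ to be symmetric with $\Delta_K(1)=1$. Let $\Bl_K\colon H_K\times H_K\to\Q(t)/\La$ be the Blanchfield form, with the sign fixed in Section~\ref{sub:forms}. Let $\E_n(K)\subseteq\La$ be the $n$th elementary ideal, which is generated by the minors of size $r-n+1$ of an $r\times r$ presentation matrix of $H_K$. Thus $\E_0(K)=0$, and $\E_n(K)=\La$ exactly when $n>m(K)$. Given $\xi_1,\dots,\xi_n\in H_K$, choose lifts $b_{ij}\in\Q(t)$ of $\Bl_K(\xi_i,\xi_j)$ and define
\[\delta(\xi_1,\dots,\xi_n):=\Delta_K\cdot\det(b_{ij})\in\La/\E_n(K).\]
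Lemma~\ref{lem:delta} shows that this is well defined. The following is our main theorem. In it $Q_N$ is the intersection form of $N$.

\begin{theorem}\label{thm:main}
Let $K\subseteq\partial N$ be a knot, let $g\ge0$, and set $n:=b_2(N)+2g$. Then $K$ bounds a $\Z$-surface of genus $g$ in $N$ if and only if the following conditions hold.
\begin{enumerate}
\item For every $\omega\in S^1$, we have $|\sigma_\omega(K)+\sign Q_N|+\eta_\omega(K)\le n$.
\item\label{it:det} There are $\xi_1,\dots,\xi_n\in H_K$ with $\delta(\xi_1,\dots,\xi_n)\equiv(-1)^g\det Q_N \pmod{\E_n(K)}$.
\item If $g=0$ and $N$ is spin, then $\Arf(K)=0$.
\end{enumerate}
Condition~\eqref{it:det} always holds if $n>m(K)$, and always fails if $n<m(K)$. There is an algorithm that decides whether the three conditions hold.
\end{theorem}

For $n=0$, condition~\eqref{it:det} reads $\Delta_K=1$. For $n=1$ it is the condition in the criterion of Murakami and Fogel for algebraic unknotting number one \cite{Mur,Fog}. For $n=2$, related obstructions from the double branched cover appear in \cite{BF1,FL}. The content of the theorem is that there are no further obstructions.

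\subsection{Application to the algebraic unknotting number}

The \emph{algebraic unknotting number} $u_a(K)$ is the least number of crossing changes that turn $K$ into a knot with Alexander polynomial one. Set $\beta_\pm(K):=\frac12\max_\omega(\eta_\omega(K)\pm\sigma_\omega(K))$.

\begin{theorem}\label{thm:ua}
If $\beta_+(K)+\beta_-(K)>m(K)$, then $u_a(K)=\beta_+(K)+\beta_-(K)$. Otherwise $u_a(K)$ is $m(K)$ or $m(K)+1$. There is an algorithm that computes $u_a(K)$ from a Seifert matrix.
\end{theorem}

Borodzik and Friedl identified $u_a$ with the minimal size of a suitable presentation of $\Bl_K$ \cite{BF1,BF3}, and solved the analogous problem over $\R[t^{\pm1}]$ \cite{BF2}. Rank one forms and their bearing on $u_a$ are studied in \cite{BP}. To our knowledge, neither $u_a$ nor $g_\Z$ was known to be computable.

\subsection{A destabilisation theorem for Hermitian forms}

All of these results come from the next theorem, which lowers the size of a presentation by two. Write $U$ for the hyperbolic plane over $\Z$.

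\begin{theorem}\label{thm:destab}
Let $(L,\la)$ be a Hermitian form on $\La^r$, $r\ge3$, with $L(1)\cong Q\oplus U$ for a unimodular form $Q$. Let $I\subseteq\La$ be the ideal generated by the $3\times3$ minors of a matrix for $\la$. Suppose that
\begin{enumerate}[(a)]
\item for every $\omega\in S^1$, the complex form $L(\omega)$ takes both positive and negative values;
\item there is a $y\in L$ with $\la(y,y)\in I$ and $\la(L,y)+I=\La$.
\end{enumerate}
Then there is a Hermitian form $M$ on $\La^{r-2}$ with $M(1)\cong Q$ and with the same boundary linking form as $L$.
\end{theorem}

Cancellation theorems, such as the one used in \cite{CP}, assume that hyperbolic summands are present. Here we must produce an isotropic vector in a form that may be nearly definite, and this takes arithmetic. The key observation is that a sufficiently general rank three sublattice of $L$ is still isotropic at every closed point of the arithmetic surface $\operatorname{Spec}\Z[t+t^{-1}]$. A rank three form is a Pfister neighbour, so it obeys a local-to-global principle over $\Q(t)$; Pourchet \cite{Pou} used a principle of this kind for sums of five squares. This yields one isotropic vector. We then use it to construct another, which is unimodular along the curve $\det L=0$, and that is enough to define $M$. For finite cyclic knot groups, a splitting theorem plays a similar role in the work of Lee and Wilczy\'nski \cite{LW}.

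\subsection*{Organisation}
Section~\ref{sec:pres} translates the existence of surfaces into algebra. Section~\ref{sec:local} contains local results and a general position lemma. Section~\ref{sec:rational} constructs isotropic vectors over $\Q(t)$, and Section~\ref{sec:integral} proves Theorem~\ref{thm:destab}. Section~\ref{sec:proofs} deduces the remaining results.

\subsection*{Conventions}
\begin{enumerate}
\item The involution on $\La$ is $\ol t=t^{-1}$. We set $x:=t+t^{-1}$, $\theta:=t-t^{-1}$ and $R:=\Z[x]$. Then $R$ is the fixed ring, $\La=R\oplus Rt$ and $\theta^2=x^2-4$.
\item We write $\Tr(a):=a+\ol a$. Note that $\Tr(t-1)=x-2$ and that $\Tr(\La)$ is the maximal ideal $\m_0:=(2,x)$ of $R$.
\item Evaluation always refers to the variable $t$, including for elements of $R$.
\item A \emph{form} is a finitely generated free $\La$-module $L$ with a Hermitian pairing $\la$, linear in the first variable. If $A$ is its matrix, then $\la(v,w)=w^*Av$, where $*$ is the conjugate transpose.
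\item Finitely generated reflexive $\La$-modules are projective, because $\La$ is regular of dimension two. They are therefore free \cite[Chapter~V, Corollary~4.12]{Lam2}.
\end{enumerate}

\section{$\Z$-surfaces and presentations of the Blanchfield form}\label{sec:pres}

In Subsection~\ref{sub:forms} we review presentations and check that $\delta$ is well defined. In Subsection~\ref{sub:surfaces} we relate presentations to surfaces.

\subsection{Presentations}\label{sub:forms}

Let $L$ be a form with $\det L\ne0$, and let $L^\#:=\{v\in L\otimes\Q(t):\la(v,L)\subseteq\La\}$. The \emph{boundary linking form} of $L$ is the $\Q(t)/\La$-valued pairing on $L^\#/L$ induced by $\la$. We say that $L$ \emph{presents} it. In terms of a matrix $A$, it is the pairing $w^*A^{-1}v$ on the cokernel of $A$.

In a symplectic basis, a $2k\times 2k$ Seifert matrix of $K$ has the shape $V=\bsm B&C+1\\ C^T&D\esm$ with $B$ and $D$ symmetric. The exterior of the pushed-in Seifert surface has equivariant intersection form $(1-t)V+(1-t^{-1})V^T$; see \cite{Ko} and \cite[Section~7.3]{CP}. Dividing the first $k$ rows by $1-t$ and the first $k$ columns by $1-t^{-1}$ gives
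\[A_K:=\begin{pmatrix}B&1+(1-t^{-1})C\\ 1+(1-t)C^T&(2-x)D\end{pmatrix}.\]
This matrix presents the Blanchfield form \cite{Ko,BF1}, and we fix the sign of $\Bl_K$ by this statement. The form $A_K(1)$ is unimodular of signature zero. If $\Arf(K)=0$, we choose the basis so that $B$ has even diagonal, and then $A_K(1)\cong U^{k}$.

If $L$ is any form presenting $\Bl_K$, then $L(1)$ is unimodular and $\det L=\det L(1)\cdot\Delta_K$. Moreover, by \cite[Section~3]{BF1},
\begin{equation}\label{eq:sign}
\sign L(\omega)=\sigma_\omega(K)+\sign L(1),\qquad \operatorname{null}L(\omega)=\eta_\omega(K)\qquad(\omega\in S^1).
\end{equation}

\begin{lemma}\label{lem:delta}
The element $\delta(\xi_1,\dots,\xi_n)\in\La/\E_n(K)$ is well defined. If $n<m(K)$, it is not a unit.
\end{lemma}

\begin{proof}
Let an $r\times r$ matrix $A$ present $\Bl_K$, and let the columns of $X$ represent the $\xi_i$. Up to transposition, a matrix of lifts is $b=X^*A^{-1}X-Y$, with $Y$ a matrix over $\La$. We have
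\begin{equation}\label{eq:border}
\det\begin{pmatrix}A&X\\X^*&Y\end{pmatrix}=(-1)^n\det A\cdot\det b .
\end{equation}
Hence $\Delta_K\det b\in\La$. Changing one entry of $Y$ changes \eqref{eq:border} by a multiple of a cofactor. Expand this cofactor along the $n-1$ remaining rows and columns of the border. The result is a combination of minors of $A$ of size at least $r-n+1$, so it lies in $\E_n(K)$.

If $n<m(K)$, there is a maximal ideal modulo which $A$ has rank less than $r-n$. It contains $\E_n(K)$. Modulo this ideal the bordered matrix has rank less than $r+n$, so \eqref{eq:border} vanishes.
\end{proof}

\subsection{From presentations to surfaces}\label{sub:surfaces}

Let $T_g$ be the linking form on $(\La/(t-1))^{2g}$ given by $(t-1)^{-1}$ times the standard symplectic matrix. The equivariant intersection form of the exterior of a genus $g$ $\Z$-surface for $K$ presents $\Bl_K\oplus T_g$ \cite[Propositions~3.5, 5.6 and~5.7]{CP}. We use the following realisation theorem \cite{CPP}: a form $L$ is the equivariant intersection form of the exterior of a genus $g$ $\Z$-surface for $K$ in $N$ if and only if $L$ presents $\Bl_K\oplus T_g$ and $L(1)\cong Q_N\oplus(0)^{2g}$.

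For $N=D^4$ the next proposition is due to Feller and Lewark \cite{FL}.

\begin{proposition}\label{prop:translate}
The knot $K$ bounds a genus $g$ $\Z$-surface in $N$ if and only if $\Bl_K$ is presented by a form $M$ with $M(1)\cong Q_N\oplus G$, where $G$ is unimodular and metabolic of rank $2g$.
\end{proposition}

\begin{proof}
Let $L$ be the form of a surface exterior. Choose a Lagrangian summand of $T_g$, and let $M\subseteq L^\#$ be its preimage. The module $L^\#/M\cong H_K\oplus(\La/(t-1))^g$ has projective dimension at most one, so $M$ is free. The pairing on $M$ is $\La$-valued and presents $\Bl_K$. The map $L(1)\to M(1)$ preserves the forms and has a kernel of rank $g$. Its image therefore consists of $Q_N$ and a totally isotropic subgroup of rank $g$ orthogonal to $Q_N$. Thus $M(1)$ has the stated shape.

Conversely, choose a basis of $M$ in which $M(1)=Q_N\oplus\bsm0&1\\1&*\esm$, with $g\times g$ blocks. Multiply the last $g$ basis vectors by $1-t$ to obtain a sublattice $L$. Then $L(1)=Q_N\oplus(0)^{2g}$ and $\det L=\pm(2-x)^g\Delta_K$. Since $\Delta_K$ and $t-1$ are comaximal, and $L$ agrees with $M$ after inverting $t-1$, the form $L$ presents $\Bl_K\oplus T$ for a $(t-1)$-primary linking form $T$. The surjection $T\to T/(t-1)T\cong\Z^{2g}$ is an isomorphism at the prime $(t-1)$, by comparing lengths. A module with a square presentation matrix of nonzero determinant has no embedded primes, so this surjection is an isomorphism. The pairing on $T$ is nonsingular and Hermitian. It is thus $(t-1)^{-1}$ times a unimodular skew form over $\Z$, and so $T\cong T_g$. Now apply the realisation theorem.
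\end{proof}

\section{Local results and general position}\label{sec:local}

Subsection~\ref{sub:splitting} finds isotropic vectors over complete local rings. Subsection~\ref{sub:general} proves the general position lemma that we use to combine them.

\subsection{Splitting vectors}\label{sub:splitting}

For an $R$-algebra $S$, write $\La_S:=\La\otimes_RS$ and $L_S:=L\otimes_RS$. A vector $v\in L_S$ is \emph{unimodular} if $\la(L_S,v)=\La_S$. It is a \emph{splitting vector} if in addition $\la(v,v)=0$. A \emph{hyperbolic pair} consists of isotropic vectors $v,w$ with $\la(w,v)=1$. If $\Tr(\mu)=1$ for some $\mu\in\La_S$, then every splitting vector $v$ belongs to a hyperbolic pair: take $w$ with $\la(w,v)=1$ and replace it by $w-\mu\la(w,w)v$.

For a prime $\p$ of $R$, the words ``at $\p$'' refer to the completed localisation $S=\wh R_\p$. Such a $\mu$ exists at every $\p\ne\m_0$. A height one prime is \emph{horizontal} if it contains no nonzero integer; the horizontal primes correspond to the closed points of $\operatorname{Spec}\Q[x]$. The \emph{rank of $L$ at $\p$} is the rank of its matrix modulo a prime of $\La$ above $\p$. By Hermitian symmetry it does not depend on that prime.

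We call $\p$ \emph{ramified} if it contains $x^2-4$. If $\p$ is unramified, with residue field $k$, then $\La_k$ is a quadratic \'etale $k$-algebra. Over an algebraic closure we have $L_{\ol k}=W'\oplus W''$, and
\begin{equation}\label{eq:split}
\la(v,w)=(\langle v',w''\rangle,\langle w',v''\rangle)\in\ol k\times\ol k
\end{equation}
for a bilinear pairing $W'\times W''\to\ol k$ whose rank is the rank of $L$ at $\p$. If $\p\neq\m_0$ is ramified, then $\la$ reduces to a symmetric bilinear form over $k$, and $\operatorname{char}k\ne2$.

\begin{lemma}\label{lem:hensel}
Let $y$ be unimodular at $\p$. If $\p\ne\m_0$ and $\la(y,y)\in\p$, then there is a splitting vector at $\p$ congruent to $y$ modulo $\la(y,y)$. If $\p=\m_0$ and $\la(y,y)\in\m_0^3$, then there is a splitting vector at $\m_0$.
\end{lemma}

\begin{proof}
Choose $w$ with $\la(w,y)=1$. Then
\begin{equation}\label{eq:hensel}
\la(y+aw,y+aw)=\la(y,y)+\Tr(a)+a\ol a\,\la(w,w).
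\end{equation}
In the first case put $a=\mu s$ and solve for $s\in\la(y,y)\wh R_\p$ by Hensel's lemma. In the second case use $\m_0^{j+1}=\Tr(\m_0^j\La)$. If $a\in\m_0^2\La$ makes \eqref{eq:hensel} lie in $\m_0^{j+1}$, with $j\geq2$, then a correction of $a$ in $\m_0^j\La$ makes it lie in $\m_0^{j+2}$. Pass to the limit. In both cases $y+aw$ is still unimodular.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $L$ be a form.
\begin{enumerate}
\item\label{it:plane} If $\p$ is unramified, $L$ has rank at least two at $\p$, and $v$ is unimodular at $\p$, then there is a $w$ such that the Gram matrix of $v,w$ is nonsingular at $\p$.
\item\label{it:rank} Let $\m\ne\m_0$ be maximal. Then $L$ has a splitting vector at $\m$ if its rank at $\m$ is at least three, or if its rank is two and $\m$ is unramified.
\item\label{it:extend} Let $\m\ne\m_0$ be maximal. Suppose that $L$ has a splitting vector at $\m$ and that $v\in L$ is unimodular at $\m$. Then there is a $w_\m\in L$ such that, for all $w\equiv w_\m\pmod\m$, the span of $v$ and $w$ has a splitting vector at $\m$.
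\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hensel} we may work over the residue field. For \eqref{it:plane}, if $\la(v,v)=0$ take $w$ with $\la(w,v)=1$. Otherwise $\la$ is nonzero on $v^\perp$. The trace form of $\La_k$ is nondegenerate, so $v^\perp$ contains a $w$ with $\la(w,w)\neq0$.

For \eqref{it:rank}, the residue field is finite. In the unramified case the norm is surjective, so a form of rank at least two contains $\langle1,-1\rangle$. In the ramified case, nondegenerate ternary quadratic forms over finite fields are isotropic.

In the unramified case \eqref{it:extend} follows from \eqref{it:plane} and \eqref{it:rank}. In the ramified case, if $v$ is isotropic take $w_\m$ with $\la(w_\m,v)\ne0$. If $v$ is not isotropic, take an isotropic $w_\m$ with $\la(w_\m,v)\ne0$. One exists because a nondegenerate isotropic quadratic space is spanned by its isotropic vectors.
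\end{proof}

\begin{remark}\label{rem:primitive}
Suppose that $\det L\neq0$ and that $v\in L\otimes\Q(t)$ is unimodular at each prime factor of $\det L$. Rescale $v$ by an element of $\Q(t)$ to get a vector in $L$ whose coordinates have no common factor. This vector is unimodular at every height one prime, and hence at all but finitely many maximal ideals.
\end{remark}

\subsection{General position}\label{sub:general}

The next lemma is a variant of strong approximation off a subset of codimension two in affine space. Reducing to a line, as we do in the proof, is a standard device; compare \cite{CX}. We consider two situations.
\begin{enumerate}[(A)]
\item $S=R$, and $\cT$ is the set of primes containing a given nonzero ideal. Its members of height one are called \emph{generic}.
\item $S=\wh R_\m$ for a maximal ideal $\m$, and $\cT$ is the set of non-maximal primes of $S$. The zero ideal is called \emph{generic}.
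\end{enumerate}

\begin{lemma}\label{lem:general}
Let $\fa\subseteq S$ be an ideal, and let $\cT'$ consist of the members of $\cT$ not containing $\fa$. Let $Z\subseteq\mathbb A^l_S$ be closed. Suppose that for every $\p\in\cT'$ the fibre $Z_\p$ misses some rational point, and that it has codimension at least two if $\p$ is generic. Then every coset of $\fa S^l$ contains a point whose reduction lies outside $Z_\p$ for all $\p\in\cT'$.
\end{lemma}

\begin{proof}
We make two observations. The first is that if a closed subset of an affine space over $S$ has empty fibres at the generic members of $\cT'$, then it has nonempty fibres at only finitely many members of $\cT'$. This follows from Chevalley's theorem.

The second is that the lemma holds, with no assumption on codimension, for any finite subset of $\cT'$ and any closed subsets of the corresponding fibres that each miss a rational point. The Chinese remainder theorem deals with the maximal ideals, after which we replace $\fa$ by its product with them. By prime avoidance there is a $\pi\in\fa$ that is neither zero nor a unit modulo each remaining prime. Its powers are then distinct modulo each of these primes. Given $y$ in the coset, consider the points $y+(\pi^{n_1},\dots,\pi^{n_l})$ with $1\le n_i\le n$. The proportion of them that lie in a given proper closed subset of a fibre tends to zero as $n\to\infty$. This proves the second observation.

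Now choose $y_0$ in the coset that avoids $Z$ at the generic members of $\cT'$. It fails to avoid $Z$ only at a finite set $F\subseteq\cT'$. At each generic $\p$, the union of the lines joining $y_0$ to $Z_\p$ lies in a proper closed subset. Choose $y_1$ in the coset that avoids these subsets, and avoids $Z$ at the members of $F$. The line $s\mapsto y_0+s(y_1-y_0)$ misses $Z$ at the generic primes, so it meets $Z$ over only finitely many members of $\cT'$. Over each of them, one of $s=0$ and $s=1$ avoids $Z$. The second observation, applied to the line and the unit ideal, gives an $s\in S$ that avoids $Z$ over all of them.
\end{proof}

\section{Isotropic vectors over $\Q(t)$}\label{sec:rational}

This section proves that a form which is isotropic locally is isotropic over $\Q(t)$. Subsection~\ref{sub:three} treats rank three, and Subsection~\ref{sub:reduce} reduces the general case to it.

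\begin{definition}
A form $L$ is \emph{locally split} if $L(\omega)$ takes both signs for every $\omega\in S^1$, and $L$ has a splitting vector at every maximal ideal of $R$.
\end{definition}

A form that contains a locally split sublattice is locally split. A locally split form has rank at least two at every prime.

We use three classical facts about quadratic forms. They are the Hasse--Minkowski theorem, the fact that an isotropic Pfister form is hyperbolic, and Milnor's theorem that a Witt class over $\Q(x)$ comes from $\Q$ if its second residues at all primes of $\Q[x]$ vanish; see \cite[Chapters~VI, IX and~X]{Lam1}. We also use weak approximation for the nonzero isotropic vectors of a nondegenerate isotropic quadratic form in at least three variables. It holds because they form a smooth rational variety.

\subsection{Forms of rank three}\label{sub:three}

\begin{lemma}\label{lem:horizontal}
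A locally split form $L$ has a splitting vector at every horizontal prime $P$.
\end{lemma}

\begin{proof}
Let $k$ be the residue field at $P$, which is a number field. By Lemma~\ref{lem:hensel} it suffices to find a splitting vector over $k$. If $\La_k\cong k\times k$, then one exists by \eqref{eq:split}, because the rank is at least two. Otherwise consider the quadratic form $v\mapsto\la(v,v)$ over $k$, modulo its radical, and call it $q$. A nonzero isotropic vector of $q$ lifts to a splitting vector. We check that $q$ is isotropic at each place $w$ of $k$.

Suppose that $w$ is finite and $x$ is integral at $w$. Then $R\to k_w$ extends to $\wh R_\m$ for a maximal ideal $\m$, and a splitting vector at $\m$ gives an isotropic vector of $q$. If $w$ is real and $|x|\le2$, then $q$ is indefinite at $w$ by hypothesis. This covers all places when $P$ is ramified. At any other place, $t^2-xt+1$ has two distinct roots in $k_w$, so $q$ is isotropic by \eqref{eq:split}. The Hasse--Minkowski theorem completes the proof.
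\end{proof}

\begin{proposition}\label{prop:three}
A locally split form of rank three has a nonzero isotropic vector.
\end{proposition}

\begin{proof}
We may assume that the form is nondegenerate. Diagonalise it over $\Q(t)$ as $\langle a,b,c\rangle$, with $a,b,c\in\Q(x)$. The quadratic form $v\mapsto\la(v,v)$ over $\Q(x)$ is similar to $q:=\langle1,4-x^2\rangle\otimes\langle ab,bc,ca\rangle$. This is a six-dimensional subform of the Pfister form
\[\varphi:=\langle1,4-x^2\rangle\otimes\langle1,ab\rangle\otimes\langle1,bc\rangle .\]
By Lemma~\ref{lem:horizontal}, $q$ is isotropic over the completion of $\Q(x)$ at each prime of $\Q[x]$. So $\varphi$ is hyperbolic over each of these completions. By Milnor's theorem the Witt class of $\varphi$ comes from $\Q$. It vanishes over $\Q((x))$, and so it is zero. Thus $\varphi$ has a four-dimensional totally isotropic subspace. This meets the six-dimensional subspace $q$ nontrivially.
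\end{proof}

\subsection{Reduction to rank three}\label{sub:reduce}

\begin{theorem}\label{thm:rational}
Let $L$ be a locally split form of rank $r\ge3$ with $L(1)$ unimodular. Then $L$ contains a locally split sublattice of rank three. In particular $L$ has a nonzero isotropic vector.
\end{theorem}

\begin{proof}
Set $\Delta:=\det L\in R$. As $\Delta(1)=\pm1$, the prime factors of $\Delta$ are horizontal and unramified, and $L(-1)$ is nondegenerate.

We use the following elementary fact. Let an open subset of $[0,\pi]\times\C^r$ have nonempty connected fibres over $[0,\pi]$. Then it has a continuous section with any prescribed values in the fibres over $0$ and $\pi$; one joins local constant sections by paths in the fibres. Suppose that these two values are real. Extend the section to $S^1$ by complex conjugation. It can then be approximated uniformly by vectors of real Laurent polynomials with the same values at $t=\pm1$.

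\medbreak
\noindent\emph{Step 1: the first vector.}
The positive vectors of $L(\omega)$ form a nonempty connected set. So there is a $v_1\in L\otimes\Q$ with $\la(v_1,v_1)>0$ on $S^1$. After a small perturbation, $v_1$ is unimodular at the prime factors of $\Delta$. Rescale as in Remark~\ref{rem:primitive}. The scalar has no zero or pole on $S^1$, so positivity is preserved. Now $v_1\in L$ is unimodular outside a finite set $\Sigma_1$ of maximal ideals of $R$. Add $\m_0$ to $\Sigma_1$. Let $\Pi$ be the set of residue characteristics occurring in $\Sigma_1$, and also add the ideals $(p,x\pm2)$ for $p\in\Pi$. Choose a splitting vector $s_\m$ at each $\m\in\Sigma_1$.

\medbreak
\noindent\emph{Step 2: the second vector.}
Write $G(u):=\la(v_1,v_1)\la(u,u)-\la(u,v_1)\la(v_1,u)$. We claim that there is a $v_2\in L$ with the following properties.
\begin{enumerate}[(i)]
\item $G(v_2)<0$ on $S^1$.
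\item The vectors $v_2(1)$ and $v_2(-1)$ are isotropic.
\item For each $\m\in\Sigma_1$, the vector $v_2$ is a unit multiple of $s_\m$ modulo $\m^3$.
\item $G(v_2)$ and $\Delta$ have no common factor.
\end{enumerate}

First we find local solutions. In $L(\omega)$, the inequality $G(u)<0$ says that the projection of $u$ to $v_1^\perp$ is negative. This defines a nonempty connected set. For $\omega=\pm1$, the set contains a real isotropic vector, namely any one that is not orthogonal to $v_1$. Hence there is a $u_\infty\in L\otimes_\Z\R$ satisfying (i) and (ii). For $p\in\Pi$, the Chinese remainder theorem gives a $u_p\in L\otimes_\Z\Z_p$ that is congruent to $s_\m$ modulo $\m^3\cap(x^2-4)$, for every $\m\in\Sigma_1$ containing $p$. The vectors $u_p(\pm1)$ are nonzero and isotropic.

Every vector can be written uniquely as
\[u=\tfrac{1+t}2\,u(1)+\tfrac{1-t}2\,u(-1)+(t^2-1)z .\]
Restrict $z$ to have degree at most some large bound. By Lemma~\ref{lem:horizontal}, the forms $L(\pm1)$ are isotropic over $\Q$. Apply weak approximation to $u(1)$, $u(-1)$ and the coefficients of $z$. We obtain a $u\in L\otimes\Q$ that satisfies (ii) and is as close as we wish to $u_\infty$ and to each $u_p$. Condition (iv) is Zariski open in $z$. It is nonempty by Lemma~\ref{lem:finite}~\eqref{it:plane}, as $t^2-1$ is a unit at the prime factors of $\Delta$. So a further small perturbation of $z$ achieves it. Finally multiply $u$ by an integer prime to $\Pi$ to clear denominators. This proves the claim.

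Let $L_2\subseteq L$ be the saturation of the span of $v_1$ and $v_2$. It is reflexive, hence free of rank two. Put $d:=\det L_2\in R$, and note that $G(v_2)=a\ol a\,d$ for some $a\in\La$. Therefore $d<0$ on $S^1$, and $d$ is prime to $\Delta$. By (ii), $-d(1)$ and $-d(-1)$ are nonzero squares. It follows that $L_2$ has a splitting vector at each maximal ideal $\m\ne\m_0$ with $d\notin\m$. Indeed, if $\m$ is unramified use Lemma~\ref{lem:finite}~\eqref{it:rank}, and if $\m$ is ramified then $L_2$ reduces to a hyperbolic plane. Note also that at each maximal ideal, at least one of $v_1$ and $v_2$ is unimodular in $L$.

\medbreak
\noindent\emph{Step 3: the third vector.}
Let $\Sigma_2$ consist of $\m_0$ and the ramified maximal ideals containing $d$. It is finite because $d(\pm1)\ne0$. For each $\m\in\Sigma_2$ there is a congruence condition on $w$ modulo $\m$ which ensures that $L_2+\La w$ has a splitting vector at $\m$. For $\m\neq\m_0$ this is Lemma~\ref{lem:finite}~\eqref{it:extend}. For $\m_0$, require $\la(w,v_2)$ to be a unit, and use (iii) and Lemma~\ref{lem:hensel}.

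Regard $L$ as the set of points of $\mathbb A^{2r}_R$. Let $Z$ be the locus of those $w$ for which the Gram matrix of $w$ and a basis of $L_2$ has rank at most one. We apply Lemma~\ref{lem:general} in situation (A), to the primes containing $d$, with $\fa$ the product of the ideals in $\Sigma_2$. At a maximal ideal in $\cT'$, the fibre of $Z$ misses a rational point by Lemma~\ref{lem:finite}~\eqref{it:plane}.

Consider a prime factor $P$ of $d$. It is unramified and does not divide $\Delta$, so the pairing in \eqref{eq:split} is perfect. As $L_2$ is saturated, it determines planes $U'\subseteq W'$ and $U''\subseteq W''$. The pairing on $U'\times U''$ has rank at most one. If the rank is one, let $u'$ and $u''$ span its two kernels. Then each $w\in Z_P$ satisfies $\langle w',u''\rangle=\langle u',w''\rangle=0$. If the rank is zero, each $w\in Z_P$ satisfies $w'\perp U''$ or $U'\perp w''$. In both cases $Z_P$ has codimension at least two. It misses a rational point since the residue field is infinite.

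We obtain a $v_3\in L$ that satisfies the congruences at $\Sigma_2$, and such that $L_2+\La v_3$ has rank at least two at all other maximal ideals containing $d$. These ideals are unramified. Thus $L_2+\La v_3$ has a splitting vector at every maximal ideal. It takes both signs at each $\omega$, because $d<0$ on $S^1$. If $v_3\notin L_2$, then $L_2\oplus\La v_3$ is the required sublattice. If $v_3\in L_2$, adjoin any vector outside $L_2$. The last assertion follows from Proposition~\ref{prop:three}.
\end{proof}

\section{Destabilising Hermitian forms}\label{sec:integral}

In this section we prove Theorem~\ref{thm:destab}, and we keep its notation. We know how to find an isotropic vector $e$. The plan is to approximate local splitting vectors by a global vector $y$, and then to make $y$ isotropic by adding a multiple of $e$. Subsection~\ref{sub:setup} constructs $e$, Subsection~\ref{sub:choice} chooses the local vectors, and Subsection~\ref{sub:global} completes the argument.

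\subsection{The auxiliary isotropic vector}\label{sub:setup}

Set $\Delta:=\det L$. Since $\Delta\in I$ and $\Delta(1)=\pm1$, the ideals $I$ and $(t-1)$ are comaximal. Put
\[\fc:=I\cap(t-1),\qquad \fc_0:=\fc\cap R .\]
Then $\Delta\cdot(x-2)\in\fc_0\subseteq(x-2)$. As $\fc=\ol\fc$, the ideals $\fc$ and $\fc_0\La$ have the same radical. At a prime that does not contain $\fc_0$, the form $L$ has rank at least three.

Let $(v^1,w^1)$ be a hyperbolic pair spanning the summand $U$ of $L(1)$. Choose $y_0\in L$ with $y_0(1)=v^1$ that is congruent modulo $I$ to the vector in hypothesis (b). Then $\la(y_0,y_0)\in\fc_0$, and $y_0$ is unimodular at every prime containing $\fc_0$.

\begin{lemma}\label{lem:pairs}
At every maximal ideal $\m$ of $R$ there is a hyperbolic pair $(v_0,w)$ with $v_0\equiv y_0\pmod\fc$. In particular $L$ is locally split.
\end{lemma}

\begin{proof}
Suppose that $x-2\notin\m$, so that $\m\ne\m_0$. If $\fc_0\not\subseteq\m$, the congruence is vacuous and we use Lemma~\ref{lem:finite}~\eqref{it:rank}. If $\fc_0\subseteq\m$, we use Lemma~\ref{lem:hensel}.

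Suppose that $x-2\in\m$. At $\m$ we have $\fc=(t-1)$. Choose $w$ with $w(1)=w^1$ and $\la(w,y_0)=1$. Write $\la(y_0,y_0)=(x-2)c$, and note that $\la(w,w)\in(x-2)$. For $a=(t-1)s$ with $s\in\wh R_\m$, the expression \eqref{eq:hensel} becomes $(x-2)(c+s-s^2\la(w,w))$. Hensel's lemma gives an $s$ for which this vanishes. Put $v_0:=y_0+aw$, and rescale $w$ so that $\la(w,v_0)=1$. Then $\la(w,w)=(x-2)c'$ for some $c'$, and $w-(t-1)c'v_0$ is isotropic.
\end{proof}

By Theorem~\ref{thm:rational}, the quadric $\la(v,v)=0$ over $\Q(x)$ has a rational point. At each prime factor $P$ of $\Delta\cdot(x-2)$, choose a splitting vector $e_P$, using Lemma~\ref{lem:horizontal}. If $P\supseteq\fc_0$, then $y_0$ is congruent modulo $P$ to a member of a hyperbolic pair at $P$, by Lemma~\ref{lem:hensel}. In that case let $e_P$ be the other member. Weak approximation over $\Q(x)$ and Remark~\ref{rem:primitive} now give a vector $e\in L$ with the following properties.
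\begin{itemize}
\item It is isotropic, and it is unimodular outside a finite set of maximal ideals.
\item The element $b_0:=\la(y_0,e)$ is a unit at each height one prime containing $\fc_0$.
\end{itemize}
For a vector $v$ in $L_S$, define the ideal
\[J(v):=\Tr(\la(v,e)\La_S)\subseteq S .\]
It is generated by $\Tr\la(v,e)$ and $\Tr(t\la(v,e))$. Its significance is the identity
\begin{equation}\label{eq:correct}
\la(v+ae,v+ae)=\la(v,v)+\Tr(\ol a\,\la(v,e)),
\end{equation}
which shows that $v$ can be made isotropic by adding a multiple of $e$ exactly when $\la(v,v)\in J(v)$.

\subsection{The choice of local splitting vectors}\label{sub:choice}

\begin{lemma}\label{lem:primary}
At every maximal ideal $\m$ there is a splitting vector $v_\m\equiv y_0\pmod\fc$ such that $J(v_\m)$ contains a power of $\m$.
\end{lemma}

\begin{proof}
Let $S=\wh R_\m$. Take $(v_0,w)$ from Lemma~\ref{lem:pairs}, and let $L'\subseteq L_S$ be the orthogonal complement of this pair. For $u\in L'$ and $s\in S$, put
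\[v(u,s):=v_0+(x-2)u+\big(\theta s-(t-1)(x-2)\la(u,u)\big)w .\]
This vector is isotropic, and $\la(v(u,s),w)=1$, so it is a splitting vector. We seek $(u,s)\in\fc_0(L'\oplus S)$ such that $J(v(u,s))$ lies in no non-maximal prime $\p$ of $S$.

If $\p\supseteq\fc_0$, then $\p$ lies over a horizontal prime of $R$ containing $\fc_0$. So $\la(v(u,s),e)\equiv b_0$ is a unit at $\p$, and $J(v(u,s))\not\subseteq\p$ for every such $(u,s)$. For the other primes we apply Lemma~\ref{lem:general} in situation (B), with $\fa=\fc_0S$. The set $Z$ is the common zero locus of the two generators of $J(v(u,s))$. Note that $x-2$ is nonzero modulo each $\p\in\cT'$.

First consider the generic fibre, over an algebraic closure. The vectors $v(u,s)$ are precisely the isotropic vectors $v$ with $\la(v,w)=1$. By \eqref{eq:split} they form an open subset of the variety of flags consisting of a point and a hyperplane through it in $\mathbb P^{r-1}$. The set $Z$ is defined by $\langle v',e''\rangle=0$ and $\langle e',v''\rangle=0$. The first equation says that the point lies on a given hyperplane, and the second that the hyperplane contains a given point. As $r\ge3$, these are distinct irreducible divisors. So $Z$ has codimension at least two.

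Now let $\p\in\cT'$ have height one. Its residue field is infinite, so it is enough to show that $Z_\p$ is not the whole fibre. Suppose that it is. If $\p$ is unramified, then the polynomial
\[\la(v(u,s),e)=\la(v_0,e)+(x-2)\la(u,e)+\big(\theta s-(t-1)(x-2)\la(u,u)\big)\la(w,e)\]
vanishes identically modulo $\p$. The constant term gives $\la(v_0,e)=0$ and the coefficient of $s$ gives $\la(w,e)=0$. Then $\la(L',e)=0$. If $\p$ is ramified, then $\p=(x+2)$ and the value at $t=-1$ vanishes identically. This value is
\[\la(v_0,e)-4\la(u,e)-8\la(u,u)\la(w,e).\]
Since $L'(-1)$ is nondegenerate and nonzero, we reach the same three equations. In both cases this contradicts the fact that $e$ is unimodular at height one primes.
\end{proof}

\subsection{A splitting vector along the Alexander curve}\label{sub:global}

Let $R'$ be the localisation of $R$ at the set $1+\Delta\cdot(x-2)R$. Its maximal ideals correspond to the maximal ideals of $R$ that contain $\Delta\cdot(x-2)$. Evaluation at $t=1$ extends to $\La_{R'}$.

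\begin{proposition}\label{prop:curve}
There is a splitting vector $v\in L_{R'}$ with $v(1)=v^1$.
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of $\m_0$ and the following maximal ideals of $R$:
\begin{itemize}
\item those containing both $\fc_0$ and $b_0\ol{b_0}$;
\item those containing $\Delta$ that are ramified, or at which $e$ is not unimodular.
\end{itemize}
This set is finite. For $\m\in\Sigma$ take $v_\m$ from Lemma~\ref{lem:primary}, and fix $j$ such that $\m^j\subseteq J(v_\m)$ for all $\m\in\Sigma$. By the Chinese remainder theorem there is a $y\in L$ with
\begin{equation}\label{eq:cong}
y\equiv y_0\pmod\fc,\qquad y\equiv v_\m\pmod{\m^{j+1}}\quad(\m\in\Sigma).
\end{equation}
These congruences survive if we change $y$ modulo $\fa:=\fc_0\prod_{\m\in\Sigma}\m^{j+1}$.

Apply Lemma~\ref{lem:general} in situation (A), to the primes containing $\Delta$ and this ideal $\fa$. Each $\p\in\cT'$ is unramified, $e$ is unimodular at $\p$, and $L$ has rank at least three at $\p$. Let $Z_1$ be the locus $\la(y,e)=0$. Let $Z_2$ be the locus where the functionals $\la(-,y)$ and $\la(-,e)$ are linearly dependent at some prime of $\La$ above the base point. It is closed because $\La$ is finite over $R$. By \eqref{eq:split}, both loci have codimension at least two in each fibre over $\cT'$. A vector with $\la(y,e)=1$ lies in neither. So we may assume that $y$ avoids $Z_1\cup Z_2$ over all of $\cT'$.

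There are three kinds of maximal ideal $\m$ of $R'$.
\begin{enumerate}
\item If $\m\in\Sigma$, then $J(y)=J(v_\m)\supseteq\m^j$ at $\m$, by \eqref{eq:cong} and Nakayama's lemma. Also $\la(y,y)\in\m^{j+1}$. Thus $\la(y,y)\in\m J(y)$ at $\m$.
\item If $\m\notin\Sigma$ contains $\fc_0$, then $\la(y,e)$ is a unit at $\m$. As $\m\ne\m_0$, the ideal $J(y)$ is the unit ideal at $\m$.
\item Otherwise $\m\in\cT'$. Since $\m$ is unramified and $y$ avoids $Z_1$, the ideal $J(y)$ is again the unit ideal at $\m$.
\end{enumerate}
Membership of an ideal can be tested at the completions. Hence $\la(y,y)\in\mathfrak sJ(y)R'$, where $\mathfrak s:=\prod_{\m\in\Sigma}\m$. By \eqref{eq:correct} there is an $a\in\mathfrak s\La_{R'}$ such that $v:=y+ae$ is isotropic.

The vector $v$ is unimodular at ideals of the first kind because $v\equiv v_\m\pmod\m$. It is unimodular at those of the second kind because $\la(v,e)=\la(y,e)$ is a unit, and at those of the third kind because $y$ avoids $Z_2$. Finally, evaluating \eqref{eq:correct} at $t=1$ gives $2a(1)b_0(1)=0$. Since $b_0(1)\neq0$, we get $a(1)=0$ and $v(1)=v^1$.
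\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:destab}]
Rescale the vector $v$ of Proposition~\ref{prop:curve} as in Remark~\ref{rem:primitive}. The scalar is a unit of $\La_{R'}$. So now $v\in L$ is a splitting vector over $R'$ and at every height one prime, and $v(1)=\pm v^1$. Let $M$ be the double dual of the torsion-free module $v^\perp/\La v$. It is free of rank $r-2$. It is also the intersection of its localisations at height one primes, so $\la$ induces a $\La$-valued form on it.

Over any localisation in which $v$ is unimodular, $L$ is the orthogonal sum of $M$ and a nonsingular plane $\bsm0&1\\1&*\esm$. Applying this at the height one primes shows that $\det M=\pm\Delta$. Applying it over $R'$ shows that $M(1)\cong(v^1)^\perp/\Z v^1\cong Q$, and that $L$ and $M$ have the same boundary linking form after tensoring with $R'$. The modules $L^\#/L$, $M^\#/M$ and $\Delta^{-1}\La/\La$ are all annihilated by $\Delta$, so tensoring with $R'$ does not change them. Hence $L$ and $M$ present the same linking form.
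\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Subsection~\ref{sub:presentations} determines all presentation sizes of $\Bl_K$, and Subsection~\ref{sub:algorithm} shows that the criterion is decidable. Subsection~\ref{sub:applications} proves the results stated in the introduction.

\subsection{Presentations of a given size}\label{sub:presentations}

We first convert the condition on $\delta$ into hypothesis (b) of Theorem~\ref{thm:destab}.

\begin{lemma}\label{lem:border}
Let $L$ be a form of rank $n+2$, with $n\geq1$, that presents $\Bl_K$. Set $I:=\E_n(K)$. If $\delta(\xi_1,\dots,\xi_n)=-\det L(1)$ for some $\xi_i\in H_K$, then there is a $y\in L$ with $\la(y,y)\in I$ and $\la(L,y)+I=\La$.
\end{lemma}

\begin{proof}
We work over $\cO:=\La/I$, which has dimension at most one. Let $A$ be a matrix for $L$, and let the columns of $X$ represent the $\xi_i$. By \eqref{eq:border}, the determinant of $\bsm A&X\\X^*&0\esm$ is $(-1)^{n+1}$ in $\cO$. So $X$ is split injective. Its cokernel is stably free of rank two, and therefore free \cite[Chapter~IV]{Bass}. After a change of basis of determinant one, we may assume that $X=\bsm0\\1\esm$. Then the bordered determinant is $(-1)^n$ times the upper left $2\times2$ minor of $A$. Thus $L/IL$ contains a plane $\cO^2$ whose Gram matrix has determinant $-1$.

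Define an antilinear map $\iota$ of this plane by $\la(v,w)=\det(v,\iota w)$. A direct calculation shows that $\iota^2$ is minus the Gram determinant, so $\iota^2=1$. For any $z$, the vector $y:=z+\iota z$ is fixed by $\iota$. It therefore satisfies $\la(y,y)=\det(y,y)=0$. Since the plane is nonsingular, it remains to choose $z$ so that $y$ is nonzero at every maximal ideal of $\cO$.

Lift the matrix of $\iota$ to $\La$. Apply Lemma~\ref{lem:general} in situation (A), to the primes containing $I\cap R$, with $\fa=R$. Let $Z$ be the locus where $z+\iota z$ vanishes at some prime of $\La$ above the base point. At an unramified prime, $\iota$ interchanges the two summands in \eqref{eq:split}, so $Z$ is a linear subspace of codimension two. A ramified prime containing $I\cap R$ contains $\Delta_K$, so it is maximal of odd characteristic. There $\iota$ is a linear involution of determinant $-1$, and so $1+\iota\ne0$. The hypotheses of the lemma hold, and it provides $z$.
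\end{proof}

\begin{theorem}\label{thm:presentation}
Let $Q$ be a unimodular symmetric form of rank $n$ over $\Z$. Then $\Bl_K$ is presented by a form $M$ with $M(1)\cong Q$ if and only if
\begin{enumerate}
\item $|\sigma_\omega(K)+\sign Q|+\eta_\omega(K)\le n$ for all $\omega\in S^1$;
\item $\delta(\xi_1,\dots,\xi_n)=\det Q$ in $\La/\E_n(K)$, for some $\xi_i\in H_K$;
\item $\Arf(K)=0$ if $Q$ is even.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $M$ exists, with matrix $A$. Then (1) follows from \eqref{eq:sign}. The standard generators of the cokernel of $A$ have $\delta=\Delta_K\det A^{-1}=\det Q$, which gives (2). The matrices $A(1)$ and $A(-1)$ agree modulo $2$, and their diagonals agree modulo $4$. If $Q$ is even, they therefore define the same quadratic form modulo $2$. The Arf invariant of this form determines their determinants modulo $8$. So $\Delta_K(-1)\equiv1\pmod8$, which is equivalent to $\Arf(K)=0$.

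Conversely, suppose that the three conditions hold. If $n=0$, then $\Delta_K=1$ and $H_K=0$, so assume that $n\ge1$. Condition (2) and Lemma~\ref{lem:delta} imply that $n\ge m(K)$. The form $A_K\oplus Q$ presents $\Bl_K$. Its value at $t=1$ is isometric to $Q\oplus U^k$. If $Q$ is even, this holds by (3) and our choice of $A_K$. If $Q$ is odd, it follows from the classification of indefinite odd unimodular forms.

Suppose that $L$ presents $\Bl_K$ and that $L(1)\cong Q\oplus U^j$, with $j\ge1$. By \eqref{eq:sign} and (1), each $L(\omega)$ has at least $j$ positive and at least $j$ negative eigenvalues. The $3\times3$ minors of $L$ generate $\E_{n+2j-2}(K)$. If $j\ge2$, this is the unit ideal, so hypothesis (b) of Theorem~\ref{thm:destab} is vacuous. If $j=1$, that hypothesis holds by (2) and Lemma~\ref{lem:border}. In either case Theorem~\ref{thm:destab} lowers $j$ by one. The result follows by induction.
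\end{proof}

\subsection{Decidability}\label{sub:algorithm}

\begin{proposition}\label{prop:algorithm}
Given $Q$ and a Seifert matrix for $K$, one can decide whether the conditions of Theorem~\ref{thm:presentation} hold.
\end{proposition}

\begin{proof}
Conditions (1) and (3) are finite computations. Gr\"obner bases over $\Z$ allow us to compute with ideals and modules over $\La$, and to find radicals and minimal primes \cite{GTZ}. In particular we can compute $m(K)$. It remains to decide (2) when $n=m(K)\ge1$.

Put $\cO:=\La/\E_n(K)$. The module $H_K\otimes\cO$ is projective of rank $n$, so its top exterior power $D$ is invertible. The proof of Lemma~\ref{lem:delta} also shows that $\Delta_K\det(\Bl_K(\xi_i,\zeta_j))$ defines a Hermitian pairing $\phi\colon D\times D\to\cO$. Set $\varepsilon:=\det Q$. An element $u\in D$ with $\phi(u,u)=\varepsilon$ generates $D$. As $\dim\cO\le1$, the module $H_K\otimes\cO$ is then free \cite[Chapter~IV]{Bass}, and so $u$ is decomposable. Thus (2) holds if and only if $\phi(u,u)=\varepsilon$ has a solution.

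The element $\mu=(1-t)^{-1}\in\cO$ has trace one. If $\phi(u,u)=\varepsilon(1+\nu)$, then multiplying $u$ by $1-\mu\nu$ replaces $\nu$ by a multiple of $\nu^2$. So solutions lift along nilpotent ideals, and we may assume that $\cO$ is reduced. Then $\cO$ is the product of a finite ring, which can be searched, and a torsion-free ring. So assume that $\cO$ is torsion-free.

Let $\cO_F$ be the maximal order of $F:=\cO\otimes\Q$. The ring $\wt\cO:=\cO_F[t^{\pm1}]\subseteq F$ is a product of rings of $S$-integers in number fields. Find an integer $c\geq1$ with $c\cO_F\subseteq\cO$, so that $c\wt\cO\subseteq\cO$. For $\wt\cO$, one can decide whether an ideal is principal, find a generator, and compute the finitely generated unit group \cite[Chapter~7]{Coh}. Hence we can decide whether there is a solution $u$ in $\wt D:=D\otimes\wt\cO$, and find one. We can also find generators for the group of units $a$ with $a\ol a=1$. The solutions in $\wt D$ form one orbit of this group. Since $c\wt D\subseteq D$, whether a solution lies in $D$ depends only on its image in the finite module $\wt D/c\wt D$. The image of the orbit in this module can be enumerated.
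\end{proof}

\subsection{Surfaces and crossing changes}\label{sub:applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is unimodular and metabolic of rank $2g$, then $Q_N\oplus G$ has rank $n$, signature $\sign Q_N$ and determinant $(-1)^g\det Q_N$. So the conditions are necessary, by Proposition~\ref{prop:translate} and Theorem~\ref{thm:presentation}. For sufficiency apply the same two results to $Q=Q_N\oplus\langle1,-1\rangle^g$. This form is even only if $g=0$ and $N$ is spin. The last two sentences of the theorem follow from Lemma~\ref{lem:delta} and Proposition~\ref{prop:algorithm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Take $N=D^4$ in Theorem~\ref{thm:main}. The first condition says that $\beta\le2g$. The second holds if $2g>m$ and fails if $2g<m$. The third follows from the second, since for $g=0$ the second says that $\Delta_K=1$. This gives the three cases and the algorithm.
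\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:slice}]
Write $m=m(K)$. We have $\eta_\omega(K)\le m$ for all $\omega$. Perturbing $\omega$ changes the signature by at most $\eta_\omega(K)$. Therefore $\beta(K)\le\wh\sigma(K)+2m$. Theorem~\ref{thm:genus} now gives $2g_\Z(K)\le\wh\sigma(K)+2m$ when $m\ge1$. If $m=0$, then $\Delta_K=1$ and $g_\Z(K)=0$.

If $\omega\in S^1$ is a simple root of $\Delta_K$, then $\eta_\omega(K)=1$, and the signature takes the values $\sigma_\omega(K)+1$ and $\sigma_\omega(K)-1$ on the two sides of $\omega$. So if all the roots on $S^1$ are simple, then $\beta(K)=\wh\sigma(K)$. If this exceeds $m$, then $2g_\Z(K)=\wh\sigma(K)$ by Theorem~\ref{thm:genus}. The signature bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
We may assume that $p,q\ge2$. The Alexander polynomial of $T_{p,q}$ has simple roots on $S^1$, so $\wh\sigma(T_{p,q})=\beta(T_{p,q})\ge2$. The knot group has two generators, so the Alexander module is cyclic and $m(T_{p,q})=1$. Theorem~\ref{thm:genus} and the signature bound give the first assertion.

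For $\alpha\in(0,1)$ with $pq\alpha\notin\Z$, let $n_\alpha$ be the number of pairs of integers $0<i<p$, $0<j<q$ with $\alpha<i/p+j/q<\alpha+1$. The signature at $e^{2\pi\sqrt{-1}\alpha}$ is $\pm(2n_\alpha-(p-1)(q-1))$ \cite{Lit}. Hence
\[\gtop(T_{p,q})=\max_\alpha\Big|n_\alpha-\tfrac12(p-1)(q-1)\Big| .\]
As $\min(p,q)\to\infty$, the ratio $n_\alpha/pq$ tends uniformly to $1-\frac12\alpha^2-\frac12(1-\alpha)^2$. This function takes values between $1/2$ and its maximum $3/4$, which gives the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ua}]
By \cite{BF1,BF3}, $u_a(K)$ is the least rank of a form $M$ that presents $\Bl_K$ and has $M(1)\cong\langle1\rangle^a\oplus\langle-1\rangle^b$ for some $a$ and $b$. For this form, condition (1) of Theorem~\ref{thm:presentation} says that $a\ge\beta_-(K)$ and $b\ge\beta_+(K)$. Condition (2) holds if $a+b>m(K)$ and fails if $a+b<m(K)$. Condition (3) is vacuous unless $a+b=0$, when it follows from (2). Proposition~\ref{prop:algorithm} gives the algorithm.
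\end{proof}

\begin{remark}
Both possibilities in the third case of Theorem~\ref{thm:genus} occur. The knots $3_1$ and $6_1$ have unknotting number one. Their Blanchfield forms are presented by $1\times1$ matrices $\varepsilon(x-1)$ and $\varepsilon'(5-2x)$, for some signs $\varepsilon$ and $\varepsilon'$. Their connected sum has $\beta=m=2$ and $\E_2=(3,x-1)$. The values of $\delta$ are $\varepsilon\varepsilon'a(-1)^2\in\Z/3$, for $a\in\La$. Mirroring the trefoil changes the sign $\varepsilon$. So one of the two connected sums has $g_\Z=1$ and the other has $g_\Z=2$. Both have $\gtop=1$, because $6_1$ is slice.
\end{remark}

\end{document}
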